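\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\fb}{\mathfrak b}
\newcommand{\bn}{\mathbf n}
\newcommand{\bw}{\mathbf w}
\newcommand{\bM}{\mathbf M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ray}{Ray}

\begin{document}
\title[Orthonormal systems of waves in high dimensions]{Maximal estimates for orthonormal systems of wave equations in high dimensions}
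\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35L05 (primary), 35B65, 42B37 (secondary)}

\begin{abstract}
We determine asymptotically, and uniformly in the dimension $d$, the critical regularity in the maximal estimate for orthonormal systems of waves with coefficients in $\ell^\beta$, $1<\beta\le2$. With $p=\beta'$, it equals $\frac12+\frac{d-g}{2p}$, where $g=\min\{\frac{d+1}2,\,2\sqrt p+O(p^{1/3})\}$. Hence the exponent conjectured by Ko, Lee and Shiraki is correct for $p\ge(1+o(1))d^2/16$ and incorrect for $4<p<(d-1)^2/16$. We obtain the corresponding asymptotics for the Schr\"odinger equation in every dimension. The main tool is a broad--narrow decomposition for density operators, which rests on strong subadditivity of quantum entropy and on recovery maps.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Carleson asked how much Sobolev regularity of $f$ forces $e^{it\Delta}f\to f$ almost everywhere as $t\to0$. On $\R^n$ the critical exponent is $\frac n{2(n+1)}$, by \cite{Carleson,DK} for $n=1$ and by \cite{Bourgain,DGL,DZ} for $n\ge2$. Bourgain's extremal example is arithmetic.

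For the half-wave propagator on $\R^d$ no arithmetic is involved. The critical exponent is $\frac12$ \cite{Cowling,Walther}. More generally, for $q\ge2$ the local maximal operator maps $H^s$ to $L^q$ if $s>s_d(q)$ and does not if $s<s_d(q)$, where
\[
s_d(q)=\max\Big\{\frac d2-\frac dq,\ \frac{d+1}4-\frac{d-1}{2q}\Big\}.
\]
See \cite{RV}, and \cite{ALW} for endpoints. The two terms come from a focusing wave and from Knapp's example.

\subsection{Extension to orthonormal systems}
Infinitely many free fermions are described by an orthonormal system $(f_j)$ in $H^s(\R^d)$ and coefficients $\lambda\in\ell^\beta$. Bez, Lee and Nakamura \cite{BLN} posed Carleson's problem for the density of such a system. For the Schr\"odinger equation it was treated in \cite{BLN,BKS} when $s\ge\frac n4$. For waves, one asks when
\begin{equation}\label{max}
\Big\|\sup_{0\le t\le1}\sum_j|\lambda_j|\,|e^{it\sqrt{-\Delta}}f_j|^2\Big\|_{L^{q/2}(B_1)}\lesssim\|\lambda\|_{\ell^\beta}
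\end{equation}
holds for all orthonormal systems in $H^s(\R^d)$. Kinoshita, Ko and Shiraki \cite{KKS} proved that $s\ge s_d(2\beta)$ is necessary. Ko, Lee and Shiraki \cite{KLS} conjectured that the critical exponent is $\max\{s_d(q),s_d(2\beta)\}$ and reduced this to the case $q=2\beta$. They proved it, up to the endpoint, for $d=3$, for $d=2$ and $\beta\le2$, and for $d\ge4$ and $\beta\ge2$.

We study the range $1<\beta\le2$, and write $p=\beta'$. Let $s_d^*(\beta)$ be the infimum of the $s$ for which \eqref{max} holds with $q=2\beta$, and define $g_d(p)$ by
\[
s_d^*(\beta)=\frac12+\frac{d-g_d(p)}{2p}.
\]
For $d\ge3$ the results of \cite{KKS,KLS} say that
\begin{equation}\label{known}
2\le g_d(p)\le\min\Big\{p,\frac{d+1}2\Big\},
\end{equation}
and the conjecture asserts equality on the right.

\subsection{Main results}
In high dimensions neither side of \eqref{known} has the right order of magnitude in general.

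\begin{theorem}\label{t:main}
There is an absolute constant $C$ such that, for all $d\ge3$ and $2\le p<\infty$,
\[
\min\Big\{\frac{d+1}2,\ 2\sqrt p-Cp^{1/3}\Big\}\le g_d(p)\le\min\Big\{\frac{d+1}2,\ 2\sqrt p+1\Big\}.
\]
Moreover, $g_d(p)\le k+1+\frac p{k+1}$ for every integer $1\le k\le d-1$.
\end{theorem}

The last bound comes from Bourgain's example in $\R^k$, and the corresponding restriction on $s$ is needed even for $q=2$. The theorem says that this example, with $k\approx\sqrt p$, and Knapp's example are asymptotically the worst ones. It locates the range in which the conjecture holds, including the leading constant.

\begin{corollary}\label{c:threshold}
Let $d\ge3$. There is an absolute constant $C$ such that
\[
\begin{aligned}
s_d^*(\beta)&=s_d(2\beta)&&\text{if }\ \beta'\ge \tfrac1{16}d^2+Cd^{5/3},\\
s_d^*(\beta)&>s_d(2\beta)&&\text{if }\ 4<\beta'<\tfrac1{16}(d-1)^2.
\end{aligned}
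\]
\end{corollary}

Applying \eqref{max} to the tail of the series, and the result for one function to the other terms, gives the following.

\begin{corollary}
Let $d\ge3$, $1<\beta\le2$, and let $g$ be the lower bound in Theorem \ref{t:main}. If $s>\frac12+\frac{d-g}{2p}$, $\lambda\in\ell^\beta$, and $(f_j)$ is orthonormal in $H^s(\R^d)$, then $\sum_j\lambda_j|e^{it\sqrt{-\Delta}}f_j|^2\to\sum_j\lambda_j|f_j|^2$ almost everywhere as $t\to0$.
\end{corollary}

\subsubsection*{Results for the Schr\"odinger equation}
Since $C$ does not depend on $d$, we can pass to the paraboloid. Let $\tilde s_n(\beta)$ be the critical exponent in \eqref{max}, with $q=2\beta$, for $e^{it\Delta}$ on $\R^n$.

\begin{theorem}\label{t:schr}
There is an absolute constant $C$ such that, for all $n\ge1$ and $2\le p<\infty$,
\[
0\le\tilde s_n(\beta)-\max_{0\le k\le n}\Big\{\frac k{2(k+1)}+\frac{n-k}{2p}\Big\}\le C\,\frac{\min\{p,n^2\}^{1/3}}p .
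\]
\end{theorem}

We do not remove the error terms. In particular, the exact value of $g_d(p)$ below the threshold of Corollary \ref{c:threshold} is not determined here, and our sufficient conditions improve on \eqref{known} only when $p$ exceeds an absolute constant.

\subsection{Remarks on the proof}
For a single function, the method of Bourgain and Guth \cite{BG} gives an alternative at each point. Either many transversal directions contribute, or the directions lie near a subspace and lower-dimensional decoupling \cite{BD} applies. This is the basis of \cite{DZ}. It does not work pointwise for a system $F=(Ef_1,\dots,Ef_N)$ of waves. Different linear combinations of the $f_j$ may select different subspaces, and the Gram matrices of $F$ on different cubes do not commute.

We use instead the growth of the eigenvalues of these Gram matrices with the side of the cube. Fast growth forces $N$ to be small. If the growth is slow on some range of scales, we construct a resolution of the identity on $\mathbb C^N$ which splits $F$ into narrow pieces (Lemma \ref{l:measure}). This gives decoupling with an exponent that does not depend on $d$ (Proposition \ref{p:dec}).

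The construction applies the recovery theorem of Fawzi and Renner \cite{FR} repeatedly, as Li and Winter \cite{LW} did in the study of entanglement. Its model is the structure theorem of \cite{HJPW}. Its last step is an entropy form of Guth's proof \cite{Guth} of the multilinear Kakeya inequality \cite{BCT}; see \cite{CL,BSW} for quantum Loomis--Whitney inequalities. We use refined decoupling \cite{GIOW} in a weighted form close to \cite{CIW} and in lower dimension as in \cite{DORZ}, and we pass from the paraboloid to the cone as in \cite{PS}. The induction on scales follows \cite{DZ}. For related counterexamples involving one wave and a fractal measure, see \cite{DHL}.

\subsection*{Notation}
The Schatten norm is $\|\cdot\|_p$. The parameter $R$ is large, $o(1)$ refers to $R\to\infty$, and $A\lessapprox B$ means $A\le(\log R)^{O(1)}B$. An error is \emph{negligible} if its relative size is $R^{-P}$, with $P$ as large as we please. Cubes are dyadic, and scales are powers of $2$. We put $w(z)=(1+|z|)^{-10d}$.

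\section{Preliminaries}

Write $z=(x,y,t)\in\R^{d-1}\times\R\times\R$, where $y+t$ is the physical time and $(x,y-t)$ is the physical position. After a finite decomposition and a rotation, a half-wave of unit frequency has the form
\[
Ef(z)=\int_\Sigma e^{i(x\cdot\xi+y\eta+t|\xi|^2/\eta)}f(\xi,\eta)\,d\xi\, d\eta,
\]
with $\Sigma\subset\{\eta>0\}$ compact. For a finite set $X$ let $T_X=1_XEE^*1_X$, acting on $\ell^2(X)$. Let $S_X$ be the corresponding matrix for $e^{it\Delta}$, with frequencies in an annulus. For $|v|\lesssim1$ and $K\ge1$ put
\[
L_{v,K}z=\Big(\frac{x+2tv}K,\ y+x\cdot v+t|v|^2,\ \frac t{K^2}\Big),\qquad \bn(v)=(-2v,|v|^2,1).
\]
Then $\det L_{v,K}=K^{-(d+1)}$, $\|L_{v,K}\|\lesssim1$, and
\[
L_{v',K'}L_{v,K}=L_{v+v'/K,KK'},\qquad L_{v,K}\bn(v+v'/K)=K^{-2}\bn(v').
\]
The substitution $\xi=\eta v+\xi'/K$ gives $Ef=K^{-\frac{d-1}2}Ef'\circ L_{v,K}$ with $\|f'\|_2=\|f\|_2$. By dilations and the maps $L_{v,1}$, the choice of $\Sigma$, and of a sharp or smooth cutoff, affects only the constants in our estimates.

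\subsection*{Localization and duality}
The first lemma is a form of Lee's time localization \cite{Lee}.

\begin{lemma}\label{l:local}
Let $X\subset\{|t|\le R\}$ be finite and $1$-separated. Then $\|T_X\|_p^p\lesssim\sum_Q\|T_{X\cap Q}\|_p^p$, where $Q$ runs over the $R$-cubes. The same holds for $S_X$, and for $S_X$ it also holds when $X\subset B_R\times\R$.
\end{lemma}

\begin{proof}
Use a smooth cutoff. By non-stationary phase and Schur's test, the blocks joining cubes at distance $\gg R$ form an operator of norm $O(1)$. It contributes $O(\#X)$, which the diagonal entries absorb. The other blocks form $O(1)$ block diagonals. By positivity, each block has norm at most the geometric mean of the norms of two diagonal blocks.
\end{proof}

Call $X$ a \emph{graph set} if the physical positions of its points are $1$-separated. The next lemma is a discrete form of the duality principle of \cite{FS}.

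\begin{lemma}\label{l:dual}
Let $X$ range over the graph sets contained in balls of radius $R$.
\begin{enumerate}[(i)]
\item If $\|T_X\|_p^p\lesssim R^{2sp-d}\#X$, then $s_d^*(\beta)\le s$.
\item If \eqref{max} holds with $q=2$, then $\|T_X\|_p\lesssim R^{2s}$.
\end{enumerate}
The same statements hold for the Schr\"odinger equation and $S_X$.
\end{lemma}

\begin{proof}
Let $\rho=\sum\lambda_j|Ef_j|^2$, with $(f_j)$ orthonormal in $L^2$, $\lambda_j\ge0$ and $\|\lambda\|_\beta=1$. Then $\|T_X\|_p$ is the supremum of $\sum_{z\in X}\rho(z)$.

For (i), by Littlewood--Paley decomposition and scaling it suffices to bound the maximal function of $\rho$ in $L^\beta(B_R)$ by $\lessapprox R^{2s-d/p}$. Over each unit cube of $B_R$ choose a point of space-time at which $\rho$ is largest. These points form $O(1)$ graph sets. The hypothesis, applied to their subsets, gives a weak $\ell^\beta$ bound, and the strong bound follows with a logarithmic loss. For the Schr\"odinger equation the times range up to $R^2$, and we first apply Lemma \ref{l:local}.

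For (ii), $\rho$ has bounded Fourier support, so $\rho\lesssim\rho*w$. Hence $\sum_X\rho$ is bounded by an average of integrals of $\rho$ over graphs. Now use \eqref{max}, scaling and translation invariance.
\end{proof}

\subsection*{Heavy plates}
Suppose that
\begin{equation}\label{frost}
\#(X\cap B(z,r))\le\Theta r^d\qquad(z\in\R^{d+1},\ r\ge1).
\end{equation}
Graph sets satisfy this with $\Theta\lesssim1$. For $1\le r\le L\le R$ consider the plate
\[
\Pi(z,v;r,L)=\{z':|z'-z|\le L,\ |(z'-z)\cdot(v,1,|v|^2)|\le r\}.
\]
The preimage of an $r$-ball under $L_{v,K}$ is covered by $O(K)$ plates with parameters $(v;r,Kr)$. For dyadic $W\ge1$, call a plate \emph{$W$-heavy} if it contains more than $C_*(\log R)\Theta WrL^{d-1}$ points of $X$, where $C_*=C_*(d)$ is large.

\begin{lemma}\label{l:plates}
Fix $z,r,L,W$. The bounded $v$ for which $\Pi(z,v;r,L)$ is $W$-heavy are covered by the union, over dyadic $K'$ with $W\le K'\le L/r$, of $O((K'/W)^2)$ balls of radius $1/K'$.
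\end{lemma}

\begin{proof}
Let $\mu$ be the counting measure on $(X-z)\cap B_L$, and let $e_v=(v,1,|v|^2)$. The plate contains $\lesssim r\int_{|s|\le1/r}|\hat\mu(se_v)|\,ds$ points. The range $|s|\le W/L$ contributes $O(\Theta WrL^{d-1})$. So for a heavy plate, by Cauchy--Schwarz, there is $K'$ with
\[
\int_{|s|\sim K'/L}|\hat\mu(se_v)|^2ds\gtrsim\Theta^2W^2L^{2d-1}/K'.
\]
For $1/K'$-separated $v$ these segments are $\gtrsim1/L$-separated. Since $\mu$ is supported in $B_L$, the sum of the integrals is
\[
\lesssim L^d\int|\hat\mu(\zeta)|^2(1+L|\zeta|/K')^{-5d}d\zeta\lesssim L^d\cdot\Theta^2L^dK'/L,
\]
by Plancherel and \eqref{frost}. Thus there are $O((K'/W)^2)$ such $v$.
\end{proof}

\subsection*{Gram matrices}
An \emph{array} $g$ is a function on a disjoint union of copies of $\R^{d+1}$, supported at $R^{O(1)}$ points, whose values are row vectors in $\cH=\mathbb C^N$. We view it as a matrix with rows $g(z)$, and write $\|g\|$ for its $\ell^2$ norm. Its Gram matrix on a set $Q$ is
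\[
\Gamma_g(Q)=\sum_{z\in Q}g(z)^*g(z).
\]
For $L^2$ functions we replace the sum by an integral. If $U$ is an operator on scalar functions and $Ug|_Q$ depends only on $g|_{Q^*}$, then
\begin{equation}\label{loc}
\Gamma_{Ug}(Q)\le\|1_QU\|^2\,\Gamma_g(Q^*).
\end{equation}

The \emph{cut} of $g$ at scale $r$ and height $\omega$ is the array $g'$ equal to $g\,1_{[\omega,2\omega)}(\Gamma_g(Q))$ on each $r$-cube $Q$. Up to a negligible error, $g$ is the sum of $O(\log R)$ cuts at a given scale. We have $|g'(z)|\le|g(z)|$ and
\begin{equation}\label{cut}
\|\Gamma_{g'}(Q)\|\le2\omega,\qquad\sum_Q\rank\Gamma_{g'}(Q)\le\|g\|^2/\omega .
\end{equation}
By the singular value decomposition, a cut is also multiplication on the \emph{left} by a projection on each $\ell^2(Q)$. Thus it decreases the Gram matrices of unions of $r$-cubes, and it conjugates those of subsets of $r$-cubes by projections. In particular, the bounds \eqref{cut} survive later cuts at any scale. If cuts are made at increasing scales, the left projections are nested, so the result $g'$ satisfies $\langle g',g\rangle=\|g'\|^2$.

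A \emph{ray} is a segment parallel to some $\bn(v)$ with $|v|_\infty\le2$; its length is measured in the variable $t$. Let $\mathcal Q$ be a partition into dyadic boxes with sides at most $r_+$. Define $\Ray(g;\mathcal Q,r_+)$ as the infimum of $\sum_\ell\tr\Gamma_\ell$ over finite families of rays $\ell$ of length at most $r_+$ and matrices $\Gamma_\ell\ge0$ such that
\begin{equation}\label{ray}
\Gamma_g(Q)\le\sum_{\ell\cap Q\ne\emptyset}\Gamma_\ell\qquad(Q\in\mathcal Q).
\end{equation}
When $\mathcal Q$ consists of the $r_-$-cubes we write $\Ray(g;r_-,r_+)$. The square root of this quantity is subadditive. A cut at scale $r$ increases it by at most a constant factor in each of two cases:
\begin{equation}\label{safe}
\text{the $r$-cubes refine }\mathcal Q,\qquad\text{or}\qquad r\ge r_+.
\end{equation}
In the first case the left side of \eqref{ray} decreases. In the second, split each ray among the $O(1)$ cubes it meets and conjugate $\Gamma_\ell$.

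Given scales $r_-\le r_+$, let $Q_\pm$ denote cubes of side $r_\pm$. Define a pair of dual norms by
\[
\|g\|_\flat^2=\inf\Big\{\sum_{Q_+}\tr A_{Q_+}:\ \Gamma_g(Q_-)\le A_{Q_+}\text{ for all }Q_-\subset Q_+\Big\},\qquad
\|u\|_\sharp=\sup_g\frac{|\langle u,g\rangle|}{\|g\|_\flat}.
\]

\begin{lemma}\label{l:split}
\begin{enumerate}[(i)]
\item $\|u\|_\sharp^2\le\big(\sum_{Q_-}\rank\Gamma_u(Q_-)\big)\max_{Q_+}\|\Gamma_u(Q_+)\|$.
\item For $H\ge0$, any array can be written, up to a negligible error, as $g=g^\sharp+g^\flat$ with
\[
\|g^\sharp\|_\sharp^2\lessapprox R^H\|g\|^2,\qquad\|g^\flat\|_\flat^2\lessapprox R^{-H}\|g\|^2 .
\]
Here $g^\sharp$ is a sum of $\lessapprox1$ arrays obtained from $g$ by cuts at $r_-$ and $r_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $Q_-\subset Q_+$ write $g=YA_{Q_+}^{1/2}$ with $\|Y\|\le1$. The pairing on $Q_-$ is then at most $(\rank\Gamma_u(Q_-))^{1/2}(\tr\Gamma_u(Q_-)A_{Q_+})^{1/2}$. Sum by Cauchy--Schwarz.

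(ii) Cut at $r_-$ and then at $r_+$, with heights $\omega_-,\omega_+$. By (i) and \eqref{cut}, the piece $g'$ satisfies $\|g'\|_\sharp^2\le2\|g\|^2\omega_+/\omega_-$. Taking for $A_{Q_+}$ the range projection of $\Gamma_{g'}(Q_+)$ times $2\omega_-$ gives $\|g'\|_\flat^2\le2\|g\|^2\omega_-/\omega_+$. Sort the pieces according to whether $\omega_+/\omega_-\le R^H$.
\end{proof}

\section{A decoupling estimate}

Fix an integer $J\ge3$. Let $K_0$ be a large power of $2$, let $\cT=K_0^{-1}\Z^{d-1}\cap[-1,1]^{d-1}$, and write $L_\tau=L_{\tau,K_0}$ for $\tau\in\cT$. A set $S\subset\cT$ is \emph{narrow} if it lies within $A_1/K_0$ of an affine subspace of dimension at most $J-2$. The constant $A_1=A_1(d,J)$ is chosen below, and $K_0\ge A_1$. We write $\Ray_\tau$ when only directions $\bn(v)$ with $|v-\tau|_\infty\le3/K_0$ are allowed.

\subsection*{Splitting a system into narrow pieces}
A family of positive matrices of total trace $1$ is a joint state of a classical index and the quantum system $\cH$. We use the following facts about the von Neumann entropy $\mathrm H$.
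\begin{enumerate}[(E1)]
\item Conditioning decreases entropy, and relative entropy decreases when values of the index are merged \cite{LR}. A classical variable has nonnegative conditional entropy.
\item If two states are at trace distance $\delta\le1$, their values of $\mathrm H(Y|Z)$ differ by at most $4\delta\log\#Y+O(\sqrt\delta)$, whatever the dimension of $Z$ \cite{AF}.
\item For every state $\varrho_{ABC}$ there is a completely positive trace-preserving map $\cR$ from $B$ to $BC$ with $\|\varrho_{ABC}-\cR\varrho_{AB}\|_1\le2\big(\mathrm H(C|B)-\mathrm H(C|AB)\big)^{1/2}$ \cite{FR}.
\end{enumerate}

\begin{lemma}\label{l:measure}
Given $K_0$ and $\zeta>0$, there are $M_0$ and $L_0$, independent of $N$, with the following property. Let $(\Psi_\tau)_{\tau\in\cT}$ be compactly supported $\cH$-valued functions with $\sum\|\Psi_\tau\|^2=1$. Put $\Gamma_\tau=\Gamma_{\Psi_\tau}$ and $\Gamma=\sum\Gamma_\tau$. Suppose that there are $M_0$ non-overlapping intervals $[r_-,r_+]$ with $r_+/r_-=L\ge L_0$, each with a number $\fb$ such that
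\begin{equation}\label{hyp}
\max_\tau\Ray_\tau(\Psi_\tau;r_-,r_+)\le L^{-\fb},\qquad
\Big(\sum_{Q_-}\rank\Gamma(Q_-)\Big)\max_{Q_+}\|\Gamma(Q_+)\|\le L^{J\fb-\frac12}.
\end{equation}
Then, for one of the intervals, there are matrices $P_{S,Q_+}\ge0$, indexed by narrow sets $S$, such that $\sum_SP_{S,Q_+}=I$ and
\begin{equation}\label{leak}
\sum_{Q_+}\sum_S\sum_{\tau\notin S}\tr\big(P_{S,Q_+}\Gamma_\tau(Q_+)\big)\le\zeta.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: recovery.} In the state $(\Gamma_\tau(Q))_{\tau,Q}$, the entropy $\mathrm H(\tau|Q\cH)$ increases with the side of $Q$ and lies in $[0,\log\#\cT]$. On one of the intervals its increment is at most $M_0^{-1}\log\#\cT$. Apply (E3) in each $Q_+$, with $(A,B,C)=(Q_-,\cH,\tau)$, and keep the diagonal blocks in $C$. We obtain completely positive maps $\cR_\tau$, depending on $Q_+$, such that $\Phi=\sum\cR_\tau$ preserves the trace and
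\[
\sum_{\tau,Q_-}\|\cR_\tau\Gamma(Q_-)-\Gamma_\tau(Q_-)\|_1\le\delta:=2(M_0^{-1}\log\#\cT)^{1/2}.
\]
From now on $\Gamma$ and $\Gamma_\tau$ denote the families indexed by $Q_-$. It follows that
\begin{equation}\label{iter}
\|\Phi^i\Gamma-\Gamma\|_1\le i\delta,\qquad\sum_\tau\|\cR_\tau\Phi^{i-1}\Gamma-\Gamma_\tau\|_1\le i\delta.
\end{equation}

\emph{Step 2: the matrices $P_S$.} Define a random sequence by giving $(\tau_0,\dots,\tau_i)$ the probability $\tr\cR_{\tau_i}\cdots\cR_{\tau_1}\Gamma_{\tau_0}$. By \eqref{iter}, shifting it by $i$ places changes its law by at most $i\delta$. Let $n=\lceil4\#\cT/\zeta\rceil$. At most $\#\cT$ of the events $\tau_i\notin\{\tau_{i+1},\dots,\tau_{i+n}\}$, $0\le i<n$, occur together, since the labels concerned are distinct. Hence, for small $\delta$,
\[
\mathbb P(\tau_0\notin\{\tau_1,\dots,\tau_n\})\le\#\cT/n+n\delta\le\zeta/2.
\]
Assign each word $(\tau_1,\dots,\tau_n)$ to its set of letters if that set is narrow, and to $S=\emptyset$ otherwise. Let $P_S$ be the sum of $(\cR_{\tau_n}\cdots\cR_{\tau_1})^*I$ over the words assigned to $S$. To get \eqref{leak}, it suffices to show that each word which is not narrow has probability less than $\zeta'=\zeta/(2\#\cT^n)$.

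\emph{Step 3: a common substate.} Suppose that such a word has probability at least $\zeta'$. The family $\cR_{\tau_n}\cdots\cR_{\tau_1}\Gamma$ is dominated by $\Phi^n\Gamma$ and by each $\cR_{\tau_n}\cdots\cR_{\tau_i}\Phi^{i-1}\Gamma$. By \eqref{iter}, these are within $n\delta$ of $\Gamma$ and of $\cR_{\tau_n}\cdots\cR_{\tau_{i+1}}\Gamma_{\tau_i}$ respectively. The last family satisfies \eqref{ray} with $\tau_i$-rays of total trace $O(L^{-\fb})$: split the rays among the $Q_+$ and apply the maps to $\Gamma_\ell$.

If $0\le A\le B$, write $A=B^{1/2}YB^{1/2}$ with $0\le Y\le I$. Then $A'=B'^{1/2}YB'^{1/2}\le B'$, and the Powers--St\o rmer inequality gives $\|A-A'\|_1\le2\|B-B'\|_1^{1/2}$ when the traces are at most $1$. Let $\varrho$ be $\cR_{\tau_n}\cdots\cR_{\tau_1}\Gamma$ normalized to trace $1$. For large $M_0$ we conclude that $\varrho$ is as close as we wish to a state dominated by $2\Gamma/\zeta'$. For each letter $\tau$ of the word, it is also as close as we wish to a state satisfying \eqref{ray} with $\tau$-rays of total trace $O(L^{-\fb})$. Here and below, $O(\cdot)$ is independent of $L$ and $N$.

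Entropy is at most the logarithm of the rank and at least minus the logarithm of the norm. So \eqref{hyp} and (E2) give
\begin{equation}\label{upper}
\mathrm H(Q_-|Q_+\cH)_\varrho\le(J\fb-\tfrac38)\log L+O(1).
\end{equation}

\emph{Step 4: a lower bound for the entropy.} Choose letters $v_1,\dots,v_J$ of the word, each as far as possible from the affine span of its predecessors. These distances decrease and exceed $A_1/K_0$. Hence $|\sum c_i\bn(v_i)|\gtrsim_{d,J}A_1K_0^{-1}|c|$. Let $A$ be a large integer. If $A_1$ is large in terms of $A$, there are linear coordinates in which $\bn(v_i)=e_i$ and every $v_i$-ray has direction within $1/A$ of $e_i$.

In these coordinates take nested grids of sides $r_0A^\nu$, $0\le\nu\le\bar\nu$. Here $r_0\sim r_-$ exceeds the diameter of $Q_-$, and $r_0A^{\bar\nu}\sim r_+$. Let $q_\nu$ be the cube of the $\nu$th grid containing the center of $Q_-$. Let $c_\nu^i$ be the row of subcubes of $q_\nu$, parallel to $e_i$, that contains $q_{\nu-1}$. The chain rule for the coordinates of $q_{\nu-1}$ and (E1) give
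\begin{equation}\label{LW}
\mathrm H(Q_-|Q_+\cH)+O(1)\ge\sum_\nu \mathrm H(q_{\nu-1}|q_\nu\cH)\ge\sum_{i=1}^J\sum_\nu \mathrm H(q_{\nu-1}|c^i_\nu\cH).
\end{equation}

Fix $i$, and let $\varrho^i$ be the nearby state dominated by $v_i$-rays. For a cube $q$, let $\bM(q)$ be the sum of the $\Gamma_\ell$ with $\ell\cap3q\ne\emptyset$. For a row $c$, let $\bM(c)$ be the sum over the rays that meet $3q'$ for some subcube $q'\subset c$. Then $\bM(q')\le\bM(c)$. Also $\sum_{c\subset q}\bM(c)\le C_d\bM(q)$, because across $3q$ a ray moves sideways by $O_d(1)$ subcubes. Put
\[
D_\nu=\sum_{q_\nu}\tr\varrho^i(q_\nu)\big(\log\varrho^i(q_\nu)-\log\bM(q_\nu)\big).
\]
Replace $\bM(q')$ by $\bM(c)$, using operator monotonicity of the logarithm, and then merge the rows, using (E1). This gives
\[
D_{\nu-1}\ge-\mathrm H(q_{\nu-1}|c_\nu^i\cH)_{\varrho^i}+D_\nu-\log C_d .
\]
By \eqref{ray}, $D_0\le O(1)$. Also $D_{\bar\nu}\ge-\log\sum\tr\bM(q_{\bar\nu})\ge\fb\log L-O(1)$. By (E2), replacing $\varrho^i$ by $\varrho$ changes each conditional entropy by at most $1$. Therefore \eqref{LW} yields
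\[
\mathrm H(Q_-|Q_+\cH)_\varrho\ge\Big(J\fb-\frac{J(1+\log C_d)}{\log A}\Big)\log L-O(1).
\]
Choose $A=A(d,J)$ so that the fraction is at most $\frac18$. This contradicts \eqref{upper} for large $L$.
\end{proof}

\subsection*{Decoupling for a narrow piece}
Let $\langle z\rangle_0=1+|(x,K_0^{-2}y,t)|$, $w_P=K_0^{-2}\langle z\rangle_0^{-P}$, and $w_{P,\tau}=K_0^{-(d+1)}w_P\circ L_\tau$. For a partition into cubes $Q$ of side at least $K_0^2$, summing over dyadic distances gives
\begin{equation}\label{sumQ}
\sum_Q\big((1_QV)*w_{P+J(d+2),\tau}\big)^{2/J}\lesssim(V*w_{P,\tau})^{2/J}\qquad(V\ge0).
\end{equation}

\begin{lemma}\label{l:narrow}
Let $S$ be narrow. Suppose that each $G_\tau\circ L_\tau^{-1}$ has Fourier support in the part of a fixed ball where $|\eta-1|\le2K_0^{-2}$. For $V\ge0$, $\varepsilon>0$ and large $P$,
\[
\int V^{2/J}\Big|\sum_{\tau\in S}G_\tau\Big|^2\le CK_0^\varepsilon\sum_{\tau\in S}\int(V*w_{P,\tau})^{2/J}|G_\tau|^2,
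\]
with $C$ independent of $K_0$.
\end{lemma}

\begin{proof}
We may take the $G_\tau$ scalar, and by Jensen's inequality we may assume $J\le d+1$. After a map $L_{v,1}$ and a rotation, $S$ lies near $\R^{J-2}\times\{0\}$. Write $x=(x',x'')$ accordingly and freeze $(x'',y)$. As functions of $(x',t)$, the $G_\tau$ have Fourier supports in boundedly overlapping $O(K_0^{-1})$-caps of the $O(K_0^{-2})$-neighborhood of the paraboloid. Decompose them into wave packets $G_T$ of heights $c_T$, on tubes $T$ of width $K_0$ and length $K_0^2$.

Let $q=\frac{2J}{J-2}$. The refined decoupling theorem \cite[Theorem 4.2]{GIOW} says the following. If $Y$ lies in a $K_0^2$-cube and each of its points belongs to at most $\mu$ of the slightly dilated tubes of a family $\mathbb W$, then
\[
\Big\|\sum_{T\in\mathbb W}G_T\Big\|_{L^q(Y)}\lesssim K_0^\varepsilon\mu^{1/J}\Big(\sum_{T\in\mathbb W}\|G_T\|_q^q\Big)^{1/q}.
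\]
As in \eqref{sumQ}, we may suppose that $V$ is supported in such a cube. Let $V_T$ be the average of $V$ against a weight of large polynomial decay adapted to $T$. For tubes within $K_0^3$ of the cube, $K_0^{-C}\int V\le V_T\le\int V$. So, up to errors absorbed by these weights, there are $O(\log^2K_0)$ families on which $c_T\sim c$ and $V_T\sim\bar V$. On the set $Y$ where such a family has multiplicity $\sim\mu$, we have $\int_YV\lesssim K_0^\varepsilon\mu^{-1}\#\mathbb W|T|\bar V$. H\"older's inequality now gives
\[
\int_YV^{2/J}\Big|\sum_{\mathbb W}G_T\Big|^2\lesssim K_0^{O(\varepsilon)}\#\mathbb W\,|T|\,c^2\,\bar V^{2/J}.
\]
Summing proves the inequality with $V$ averaged over tubes in each slice. Integrate in $(x'',y)$, and use $|G_\tau|^2\lesssim|G_\tau|^2*w_{P,\tau}$ and Jensen's inequality. Since the tubes fit in $O(1)$ dilates of the box $\{\langle L_\tau z\rangle_0\le2\}$, the lemma follows.
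\end{proof}

\subsection*{The decoupling estimate}
Let $\Sigma=\{|\xi|_\infty\le\eta,\ |\eta-1|\le K_0^{-2}\}$ and $\mathbb L=c\Z^{d+1}$, with $c=c(d)$ a small power of $2$. By the sampling theorem, $Ef=\sum_{z'\in\mathbb L}Ef(z')\varphi(\cdot-z')$. We can take $\hat\varphi$ supported in a set as in Lemma \ref{l:narrow}, and $|\varphi(z)|\lesssim e^{-c'|z|^{1/2}}$.

Let $K=R^\epsilon$ be a power of $K_0$. Give each copy of $\R^{d+1}$ children indexed by points $v\in K^{-1}\Z^{d-1}\cap[-1,1]^{d-1}$. Fix a finite set of points $z$ in the parent copies, with $O(1)$ points in each unit cube. For an array $a$ on the lattices of the children, and a function $D\ge0$ of $z$, define
\begin{align*}
\cS a(z)&=K^{-\frac{d+1}2}\sum_v\sum_{|z'-L_{v,K}z|\le(\log R)^3}a(v,z')\,\varphi(L_{v,K}z-z'),\\
\cA D(v,z')&=K^{-(d+1)}\sum_zD(z)\,w(L_{v,K}z-z').
\end{align*}
Removing the truncation changes $\cS$ negligibly. Without it, the terms with different $v$ have boundedly overlapping Fourier supports in $(\xi,\eta)$. Hence
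\begin{equation}\label{Snorm}
\|\cS\|\lesssim1,\qquad\|1_{\{|t-t_0|\le1\}}\cS\|\lesssim K^{-1}.
\end{equation}

\begin{proposition}\label{p:dec}
Let $\epsilon_0>0$ and $0<\varkappa,l_0\le\frac1{10}$. Let $K_0$ be large and then $\epsilon$ small. Suppose that $1\le r_-$, $r_+=R^\varkappa r_-\le R$, and
\[
\Ray(a;r_-,r_+)\lessapprox R^{-\varkappa}N,\qquad\|a\|_\sharp^2\lessapprox R^HN,\qquad H+1\le J(\varkappa-l_0).
\]
Then, for $0\le D\lessapprox1$,
\[
\sum D^{2/J}|\cS a|^2\lessapprox K^{\epsilon_0}\sum(\cA D)^{2/J}|a|^2+R^{-l_0}N .
\]
\end{proposition}

\begin{proof}
Exponents in factors $K^C$ depend only on $d$ and $J$. Put $b=(\cA D)^{1/J}a$ and $\cU=D^{1/J}\cS(\cA D)^{-1/J}$. Since $\cA D\lessapprox1$, the array $b$ satisfies the hypotheses made on $a$. The operator $\cU$ has norm at most $K^C$ and links each cube to at most $K^C$ cubes of the same side. We may assume that $\|\cU b\|^2\ge\|b\|^2+R^{-l_0}N$. Then $\|b\|^2\ge K^{-C}R^{-l_0}N$.

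\emph{Step 1: subdividing the range of scales.} Take $M_0$ from Lemma \ref{l:measure} with $\zeta=1/\#\cT$. Put $M=JM_0$, $L=R^{\varkappa/M}$ and $r_j=r_-L^j$, $0\le j\le M$. Let $G$ be the column of matrices $(\Gamma_\ell^{1/2})_\ell$ from \eqref{ray} for $b$, so that $\|G\|^2\lessapprox R^{-\varkappa}N$. By \eqref{ray}, $b=\cE G$, where for each $r_0$-cube $Q$ the operator $1_Q\cE$ is a contraction depending only on the entries with $\ell\cap Q\ne\emptyset$.

Set $\Pi_0=I$ and $\mu_0=1$. Given $\Pi_{j-1}$ and a dyadic $\mu_j$, let $\Pi_j\le\Pi_{j-1}$ be the spectral projection for $[\mu_j,2\mu_j)$ of
\[
\bigoplus_{Q\text{ of side }r_j}1_Q\Pi_{j-1}\cE\cE^*\Pi_{j-1}1_Q .
\]
Then $\|1_Q\Pi_j\cE\|^2\le2\mu_j$. Counting the cubes that a ray meets, we get $\mu_j\lesssim L\mu_{j-1}$ if $\Pi_j\neq0$, and $\|\Pi_jb\|^2\lesssim\mu_j(r_+/r_j)\|G\|^2$. So, up to a negligible error, $b$ is the sum of $\lessapprox1$ arrays $g=\Pi_Mb$. On an $r_j$-cube $Q$, such an array equals $1_Q\Pi_{j-1}\cE G^Q$ with $\|G^Q\|^2\le\|1_Qg\|^2/\mu_j$. Applying \eqref{loc} to the subcubes of $Q$ gives
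\begin{equation}\label{rayj}
\Ray(g;r_{j-1},r_j)\lesssim\|b\|^2\mu_{j-1}/\mu_j .
\end{equation}
Now cut each $g$ at the scales $r_0,\dots,r_M$, with heights $\omega_0,\dots,\omega_M$. By \eqref{safe}, this preserves \eqref{rayj}.

Choose a resulting piece $b'$ with $\|\cU b\|^2\lessapprox|\langle\cU b,\cU b'\rangle|$. It suffices to prove
\begin{equation}\label{goal}
\|\cU b'\|^2\lesssim K^{\epsilon_0}\|b\|^2 .
\end{equation}
We have $\|b'\|\le\|b\|\le K^C\|b'\|$, and hence $\mu_M\ge K^{-C}R^{\varkappa-l_0}$. By \eqref{loc}, and as in Lemma \ref{l:split},
\[
\|b\|^2\lessapprox|\langle b,\cU^*\cU b'\rangle|\le K^C\|b\|_\sharp\|b'\|_\flat\le K^C\|b\|_\sharp\|b\|(\omega_0/\omega_M)^{1/2}.
\]
Thus $\omega_M/\omega_0\le K^CR^{H+l_0}$.

Write $\mu_j/\mu_{j-1}=L^{\fb_j}$ and $\omega_j/\omega_{j-1}=L^{h_j}$. By \eqref{cut}, $\|b'\|^2\le2\|b\|^2L^{h_j}$, so $L^{h_j}\ge K^{-C}$. For small $\epsilon$ the numbers $J\fb_j-h_j$ are therefore at most $J+1$. Their mean is at least
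\[
\varkappa^{-1}\big(J(\varkappa-l_0)-H-l_0-C\epsilon\big)\ge2 .
\]
Consequently
\begin{equation}\label{good}
J\fb_j-h_j\ge1\quad\text{for at least $M_0$ indices }j.
\end{equation}

\emph{Step 2: iteration.} Let $K=K_0^{\bar\nu}$, and expand each $v$ in base $K_0$ as $\tau_1+\tau_2/K_0+\cdots$, with $\tau_i\in\cT$. For a word $\bw=(\tau_1,\dots,\tau_\nu)$ put $L_\bw=L_{\tau_\nu}\cdots L_{\tau_1}$. Consider the untruncated sum $\cS((\cA D)^{-1/J}b')$ as a function on $\R^{d+1}$. Let $G_\bw$ be its part coming from the $v$ that begin with $\bw$, written in the variable $L_\bw z$ and normalized to keep its $L^2$ norm. Define
\[
V_\emptyset=D*w_{20d},\qquad V_{\bw\tau}=(V_\bw\circ L_\tau^{-1})*w_{20d},\qquad I_\nu=\sum_{|\bw|=\nu}\int V_\bw^{2/J}|G_\bw|^2,
\]
where we also sum over the parent copies. Up to a negligible error, $\|\cU b'\|^2\lesssim I_0$. Since $\int w_{20d}\langle z\rangle_0^{10d}\lesssim1$ and $\langle L_\bw z\rangle_0\lesssim\langle z\rangle_0$, uniformly in $K_0$, we have
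\begin{equation}\label{weights}
V_\bw(L_\bw z)\le C(K_0)\,C^\nu K_0^{-\nu(d+1)}\sum_{z_1}D(z_1)\,w(L_\bw(z-z_1)).
\end{equation}
Here and in the rest of the proof, $C$ is independent of $K_0$. By Jensen's inequality, $I_{\bar\nu}\le C(K_0)C^{\bar\nu}\|b\|^2$. We claim that, for each $\nu<\bar\nu$,
\begin{equation}\label{step}
I_\nu\le\#\cT\,\|b\|^2\qquad\text{or}\qquad I_\nu\le CK_0^{\epsilon_0/2}I_{\nu+1}.
\end{equation}
For large $K_0$ this proves \eqref{goal}.

Write $G_\bw=\sum_\tau G_{\bw,\tau}$ according to the next letter. Let $\Psi_\tau=(V_\bw^{1/J}G_{\bw,\tau})_\bw$, a function on a disjoint union of copies of $\R^{d+1}$. If $\sum\|\Psi_\tau\|^2\le\|b\|^2$, the first alternative holds, so assume otherwise.

By \eqref{weights}, $V_\bw(L_\bw z)\le K^C\cA D(v,z')/w(L_{v,K}z-z')$ whenever $v$ begins with $\bw$. So after truncating $\varphi$, which makes a negligible error, $\Psi_\tau$ is the image of $b'$ under a scalar operator of norm at most $K^C$ that links each cube to at most $K^C$ cubes. By \eqref{loc}, the bounds \eqref{cut} and \eqref{rayj} pass to $\Psi_\tau$ with a loss $K^C$. For \eqref{rayj}, the preimage of each ray is replaced by $K^C$ translates of its pieces, and these are $\tau$-rays. Divide by $\sum\|\Psi_\tau\|^2$. If $\epsilon$ is so small that $K^{C(J+1)}\le L^{1/2}$, then \eqref{good} gives \eqref{hyp}.

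Let $P_{S,Q}$ be given by Lemma \ref{l:measure}. On $Q$ we have
\[
|G_\bw|^2=\sum_S|G_\bw P_{S,Q}^{1/2}|^2\le2\sum_S\Big|\sum_{\tau\in S}G_{\bw,\tau}P_{S,Q}^{1/2}\Big|^2+2\#\cT\sum_S\sum_{\tau\notin S}|G_{\bw,\tau}P_{S,Q}^{1/2}|^2 .
\]
Integrate against $1_QV_\bw^{2/J}$. In the first term apply Lemma \ref{l:narrow}, then $\sum_SP_{S,Q}=I$, then \eqref{sumQ}. The total is at most $CK_0^{\epsilon_0/2}I_{\nu+1}$. By \eqref{leak}, the second term totals at most $C\sum\|\Psi_\tau\|^2$. This is at most $CI_{\nu+1}$, by $|G_{\bw,\tau}|^2\lesssim|G_{\bw,\tau}|^2*w_{20d,\tau}$ and Jensen's inequality. This proves \eqref{step}.
\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:schr}}

\subsection{Reductions}
Both sufficient conditions come from one estimate.

\begin{proposition}\label{p:main}
There are absolute constants $C_0,p_0$ with the following property. Let $d\ge3$, $p\ge p_0$, and
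\[
\Lambda=\min\Big\{\frac{d-1}2,\ 2\sqrt p-C_0p^{1/3}\Big\}.
\]
If $X\subset\{|t|\le R\}$ is finite, $1$-separated and satisfies \eqref{frost}, then for every $\varepsilon>0$
\begin{equation}\label{mainest}
\|T_X\|_p^p\lesssim_{d,p,\varepsilon}R^\varepsilon\,R^{p-1-\Lambda}\,\Theta^{2\Lambda}\,\#X.
\end{equation}
\end{proposition}

The two equations are linked by the next lemma.

\begin{lemma}\label{l:lift}
Let $1\le k\le d-1$, and let $X_0\subset B_R\subset\R^{k+1}$ be a graph set for the Schr\"odinger equation. Then
\[
X=\{(x',x'',y,t):(x',t)\in X_0,\ (x'',y)\in\{1,\dots,Y\}^{d-k}\}
\]
is a graph set for the wave equation, and $\|T_X\|_p^p\gtrsim Y^{d-k}R^{-1}\|S_{X_0}\|_p^p$ for large $Y$. Similarly, for $0\le k\le n$, the set $X'=X_0\times\{1,\dots,Y\}^{n-k}\subset\R^{n+1}$ satisfies $\|S_{X'}\|_p^p\gtrsim Y^{n-k}\|S_{X_0}\|_p^p$.
\end{lemma}

\begin{proof}
The positions $(x',x'',y-t)$ are $1$-separated. Restrict $(\xi'',\eta)$ to a small neighborhood of $(0,1)$. Then $T_X$ is a block Toeplitz matrix. Its symbol at $(\xi'',\eta)$ is unitarily equivalent to a constant multiple of $S_{X_0,\eta}$, the matrix defined by the phase $x'\cdot\xi'+t|\xi'|^2/\eta$. By Szeg\H o's limit theorem, $Y^{k-d}\|T_X\|_p^p$ tends to a constant times $\int\|S_{X_0,\eta}\|_p^p\,d\xi''d\eta$. If $|\eta-1|\le1/R$, expanding $e^{it|\xi'|^2(1-1/\eta)}$ in a power series gives $\|S_{X_0}\|_p\lesssim\|S_{X_0,\eta}\|_p$. The second claim is proved in the same way, without the variable $\eta$.
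\end{proof}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:schr}]
Proposition \ref{p:main} and Lemma \ref{l:dual} give $g_d(p)\ge1+\Lambda$ for $p\ge p_0$. For $p<p_0$ we enlarge $C$ and use \eqref{known}.

By \cite{DK,Bourgain}, for $k\ge1$ and $\varepsilon>0$ there are arbitrarily large $R$ and graph sets $X_0\subset B_R\subset\R^{k+1}$ with $\|S_{X_0}\|\ge R^{\frac k{k+1}-\varepsilon}$. The lifted set $X$ meets $O((Y/R)^{d-k})$ cubes of side $R$. If \eqref{max} holds with $q=2$, Lemmas \ref{l:local}, \ref{l:dual} and \ref{l:lift} give
\[
2sp\ge\frac{pk}{k+1}+d-k-1 .
\]
Hence $g_d(p)\le k+1+\frac p{k+1}$. If $\sqrt p\le d$, the choice $k+1=\lceil\sqrt p\,\rceil$ gives $g_d(p)\le2\sqrt p+1$. Otherwise this follows from \eqref{known}. Theorem \ref{t:main} is proved.

The same argument with $X'$ gives the lower bound in Theorem \ref{t:schr}; for $k=0$, take $X_0$ to be a point. For the upper bound, apply Lemma \ref{l:lift} with $k=n$ and Proposition \ref{p:main} with $d>\max\{n,4\sqrt p+1\}$. For graph sets $X_0\subset B_R$ this yields
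\[
\|S_{X_0}\|_p^p\lesssim R^{p-2\sqrt p+Cp^{1/3}}\#X_0,
\]
which is trivial for $p<p_0$ if $C$ is large. If $p\le(n+1)^2$, then $\min_k\{k+\frac p{k+1}\}\le2\sqrt p$, and Lemma \ref{l:dual} finishes the proof. If $p>p_1=(n+1)^2$, use $\|S_{X_0}\|_p^p\le\|S_{X_0}\|^{p-p_1}\|S_{X_0}\|_{p_1}^{p_1}$ and the bound $\|S_{X_0}\|\lesssim R^{\frac n{n+1}+\varepsilon}$ of Du and Zhang \cite{DZ}, and compare with $k=n$.
\end{proof}

\subsection{Proof of Proposition \ref{p:main}}
We choose $C_0$ first and then $p_0$, so that $\Lambda>0$. Since $\|T_X\|\lesssim R$ and $\tr T_X\lesssim\#X$, \eqref{mainest} holds with $\varepsilon=\Lambda$. Let $\varepsilon_*$ be the infimum of the admissible $\varepsilon\ge0$, and suppose that $\varepsilon_*>0$.

Let $m$ be an even integer with $p^{1/6}\le m\le2p^{1/6}$, and put
\[
\kappa=1/m,\qquad m_*=m/2-2,\qquad l_0=3/\sqrt p,\qquad\epsilon_0=\min\{1,\varepsilon_*\}/p.
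\]
We shall use Proposition \ref{p:dec} with $\varkappa=\kappa^2$ and with $J$ bounded in terms of $p$. Fix $K_0$ and $\epsilon$ suitable for all these $J$, with $\kappa^2/(2\epsilon)$ an integer. We may restrict $R$ to the powers of a fixed power of $K_0$, so that all scales are dyadic.

By Lemma \ref{l:local} we may assume that $X$ lies in an $R$-cube, and we take $\Sigma$ as in Section 3. Suppose that $T_X/R$ has $N$ eigenvalues in $[\lambda,2\lambda)$. Write $\lambda=R^{-l}$ and $\Theta=R^c$. It suffices to prove
\begin{equation}\label{target}
N\lambda^p\lessapprox R^{(1-\epsilon/2)\varepsilon_*}R^{-1-\Lambda}\,\Theta^{2\Lambda}\,\#X,
\end{equation}
since this contradicts the definition of $\varepsilon_*$. The trivial bounds above dispose of the case $c\ge\frac12$, of all the eigenvalues with $l\ge2/\sqrt p$, and of the case $N\le R^{-2\sqrt p}\#X$. We exclude these.

\subsubsection*{Levels}
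Let $f_1,\dots,f_N$ be corresponding orthonormal eigenfunctions of $E^*1_XE$, and let $F_0=R^{-1/2}(Ef_1,\dots,Ef_N)$ on $\Omega_0=X$. The \emph{levels} are the numbers $\sigma\in\epsilon\Z\cap[0,\frac12]$. At level $\sigma$, split the $f_j$ according to the dyadic cube $v+[0,R^{-\sigma})^{d-1}$ containing $\xi/\eta$, and rescale each piece by $L_{v,R^\sigma}$. The pieces, multiplied by $R^{-(1-2\sigma)/2}$, define a function $F_\sigma$ on copies of $\R^{d+1}$ indexed by $v$. Let $\Omega_{\sigma+\epsilon}$ be the set of lattice points used by $\cS$ to compute values on $\Omega_\sigma$. We restrict all arrays to these sets. Then $\|F_\sigma\|^2\lessapprox N$, and $F_\sigma=\cS F_{\sigma+\epsilon}$ up to a negligible error.

Let $\cS_\sigma$ and $\cA_\sigma$ be the iterates of $\cS$ and $\cA$ between the levels $0$ and $\sigma$. On the copy $v$, the kernel of $\cA_\sigma$ is dominated by an average of translates of $CR^{-(d+1)\sigma}w(L_{v,R^\sigma}z-z')$. So for $Z\subset X$,
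\begin{equation}\label{Abound}
\cA_\sigma1_Z\lesssim R^{-(d+1)\sigma}\max_B\#(Z\cap L_{v,R^\sigma}^{-1}B),\qquad\sum_{z'}\cA_\sigma1_Z\lesssim R^{-(d+1)\sigma}\#Z,
\end{equation}
where $B$ runs over the unit balls.

\subsubsection*{The growth of the Gram matrices}
Cut $F_0$ at the scales $R^\theta$, $\theta\in\epsilon\Z\cap[0,1]$, in increasing order, always keeping the piece of largest norm. The result $u$ satisfies
\[
\langle u,F_0\rangle=\|u\|^2\gtrapprox\lambda N.
\]
Write the height at scale $R^\theta$ as $R^{h(\theta)}\lambda N/\#X$. By \eqref{cut}, up to $o(1)$ the function $h$ is nonnegative and nondecreasing. Since $\Gamma_{F_0}(X)\le2\lambda$,
\begin{equation}\label{count}
N\lesssim R^{-h(1)}\#X .
\end{equation}
In particular $h\le2\sqrt p+1$. Put
\[
h_i=m\big(h(i\kappa)-h((i-1)\kappa)\big),\qquad \gamma_j=\max\Big\{0,\min_{j+2\le i\le m-j}h_i\Big\}
\]
for $1\le i\le m$ and $1\le j\le m_*$. Define
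\begin{equation}\label{Jdef}
H_j=\frac{\gamma_j\kappa^2}{1-\kappa}+4,\qquad J_j=\Big\lceil\frac{H_j+1}{\kappa^2-l_0}\Big\rceil\le(1+C\kappa)(\gamma_j+6m^2),
\end{equation}
where $C$ is absolute. The sequences $\gamma_j$ and $J_j$ are nondecreasing.

Let $\sigma\in((j-1)\kappa,j\kappa]$ be a level, with $j\le m_*$. The interval $[(i-1)\kappa,i\kappa]$ at which the minimum in $\gamma_j$ is attained contains at least $m-1$ intervals $[b-\kappa^2-\sigma,b-\sigma]$ with $b\in\kappa^2\Z$. For one of them, the increment of $h$ is at most $H_j-3$. We attach to the level $\sigma$ the scales
\begin{equation}\label{window}
r_+=R^{b-2\sigma},\qquad r_-=R^{-\kappa^2}r_+ .
\end{equation}
Note that $b\le1$ and $r_-\ge R^\kappa$.

Finally, let $j_0$ be the least $j\in[1,m_*]$ with $h(j\kappa)\le(d-1)j\kappa-4$, and let $j_0=m_*+1$ if there is none. Put $\theta_0=j_0\kappa$. Then
\begin{equation}\label{initial}
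h(\theta_0-\kappa)\ge(d-1)(\theta_0-\kappa)-4 .
\end{equation}

Suppose that $j_0\le m_*$. Call a copy $v$ at level $\theta_0$ \emph{exceptional for} $z\in X$ if some plate $\Pi(z,v';1,L)$ is $R^{\theta_0}$-heavy, where $L\le R^{1/2}$ is dyadic and $v'\in v+[0,R^{-\theta_0})^{d-1}$. By Lemma \ref{l:plates}, each $z$ has $\lessapprox R$ exceptional copies. Let $X_v$ be the set of $z$ for which $v$ is exceptional. Let $\mathcal Z$ be the set of $(v,z')$ with $\cA_{\theta_0}1_{X_v}(v,z')\ge R^{-1}$. By \eqref{Abound},
\begin{equation}\label{Zsize}
\#\mathcal Z\lessapprox R^{2-(d+1)\theta_0}\#X .
\end{equation}

\subsubsection*{Pruning}
We define arrays $a_\sigma$ by descending from $a_{1/2}=F_{1/2}$. Given $a_{\sigma+\epsilon}$, let $g=\cS a_{\sigma+\epsilon}$. If the level $\sigma$ is not pruned, put $a_\sigma=g$. To \emph{prune} a level $\sigma\in((j-1)\kappa,j\kappa]$, $1\le j\le m_*$, first set $g=0$ on $\mathcal Z$ if $\sigma=\theta_0$. Then apply Lemma \ref{l:split} with the scales \eqref{window} and $H=H_j$, and put $a_\sigma=g^\sharp$. In all cases $|a_\sigma|\lessapprox|\cS a_{\sigma+\epsilon}|$ pointwise, and $\|a_\sigma\|^2\lessapprox N$.

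\begin{lemma}\label{l:prune}
Whichever levels are pruned, $\|a_0\|^2\gtrapprox\lambda N$. At each pruned level, $a_\sigma$ satisfies the hypotheses of Proposition \ref{p:dec} with $J=J_j$.
\end{lemma}

\begin{proof}
For the first claim it suffices to show that each discarded array $g'$ satisfies
\begin{equation}\label{discard}
|\langle u,\cS_\sigma g'\rangle|^2\lessapprox R^{-2}\lambda N^2 .
\end{equation}
Indeed $\lambda\ge R^{-1}$, so this gives $|\langle u,a_0\rangle|\ge\frac12\|u\|^2$.

The operator $\cS_\sigma$ is bounded. It links an $r$-cube of a given copy to $\lessapprox R^\sigma$ cubes of side $R^\sigma r$, and conversely. By \eqref{loc},
\[
\|\cS_\sigma g^\flat\|_\flat^2\lessapprox R^{2\sigma}\|g^\flat\|_\flat^2\lessapprox R^{1-H_j}N,
\]
where the first norm is taken at the scales $R^\sigma r_\pm$. At those scales $\|u\|_\sharp^2\lesssim R^{H_j-3}\lambda N$, by Lemma \ref{l:split}(i) and the choice of $b$. This proves \eqref{discard} for $g^\flat$.

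Each value of $\cS_{\theta_0}^*u$ depends on $\lessapprox R^{\theta_0}$ cubes of side $R^{\theta_0}$. By \eqref{loc} and \eqref{cut}, its squared length is $\lessapprox R^{\theta_0+h(\theta_0)}\lambda N/\#X$. With \eqref{Zsize} and the choice of $j_0$, this proves \eqref{discard} for the part on $\mathcal Z$.

For the second claim only the bound for $\Ray$ remains. Fix $b\in\kappa^2\Z\cap(0,1]$. For $0<\sigma\le b/2$ put $r_+=R^{b-2\sigma}$ and $r=\max\{1,R^{-\kappa^2}r_+\}$. Let $\mathcal Q$ consist of the boxes of length $r$ in $t$ and width $\bar r=\max\{r,r_+^{1/2}\}$ in $(x,y)$. We show by descending induction that
\begin{equation}\label{rayind}
\Ray(a_\sigma;\mathcal Q,r_+)\lessapprox Nr/r_+ .
\end{equation}
For the scales \eqref{window} the boxes are the $r_-$-cubes, so this is the required bound.

At $\sigma=b/2$ all three scales equal $1$, and we use one ray for each box. Pruning preserves \eqref{rayind}: its cuts have scales in $R^{\kappa^2\Z-2\sigma}$, and so they satisfy \eqref{safe}. It remains to consider $\cS$. Use primes for the scales at level $\sigma+\epsilon$. We have $r_+=K^2r_+'$ and $\bar r\ge K\bar r'$, and either $r=K^2r'$ or $r=r'=1$. In both cases \eqref{loc} and \eqref{Snorm} give
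\[
\Gamma_{\cS a}(Q)\lesssim\frac r{K^2r'}\sum_{Q'}\Gamma_a(Q'),
\]
where $Q'$ runs over the boxes linked to $Q$. These lie in a $t$-interval of length $\lessapprox r'$, so a ray meets $\lessapprox1$ of them. If it meets one, prolong it by $\lessapprox r'$ and take its preimage under $L_{v,K}$. The new ray passes within $\lessapprox K\bar r'\le\bar r$ of $Q$, at a value of $t$ belonging to $Q$. Replace it by $\lessapprox1$ translates of pieces of length $r_+$. The total trace is then $\lessapprox\frac r{K^2r'}\cdot N\frac{r'}{r_+'}=Nr/r_+$.
\end{proof}

\subsubsection*{The case $\gamma_1\le C_0p^{1/3}$}
Here we use the definition of $\varepsilon_*$ at the scale $R/K^2$. By \eqref{Jdef}, if $p_0$ is large then $J=J_1$ satisfies $2p/J\ge2\Lambda+1$. Prune only the level $\epsilon$. Lemma \ref{l:prune} and Proposition \ref{p:dec} give
\[
\lambda N\lessapprox K^{\epsilon_0}\sum_{\Omega_\epsilon}(\cA1_X)^{2/J}|F_\epsilon|^2 .
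\]
For $z\in X$ and a child $v$, let $W(z,v)\le K$ be the least dyadic $W\ge1$ such that no plate $\Pi(z,v;r,Kr)$ with dyadic $r\le R/K$ is $W$-heavy. Let $Z_{v,W}=\{z:W(z,v)=W\}$. By Lemma \ref{l:plates}, and since $d\ge3$, each $z$ lies in $Z_{v,W}$ for $\lessapprox(K/W)^{d-1}$ values of $v$.

On $\Omega_\epsilon$ we have $\cA1_X\gtrapprox K^{-(d+1)}$. So we can fix $W$ and $\delta\lesssim1$ such that the sets $X'_v=\{z':(v,z')\in\Omega_\epsilon,\ \cA1_{Z_{v,W}}(v,z')\sim\delta\}$ satisfy
\[
\lambda N\lessapprox K^{\epsilon_0}\delta^{2/J}\sum_v\sum_{X_v'}|F_\epsilon|^2\le K^{\epsilon_0}\delta^{2/J}N^{1-\frac1p}\frac{K^2}R\Big(\sum_v\|T_{X'_v}\|_p^p\Big)^{1/p}.
\]
The last step is H\"older's inequality in Schatten classes.

The sets $X_v'$ lie in $\{|t|\le2R/K^2\}$. By \eqref{Abound},
\[
\sum_v\#X_v'\lessapprox\delta^{-1}K^{-2}W^{-(d-1)}\#X.
\]
For $r\le R/K$, the preimage of an $r$-ball contains $\lessapprox K\cdot\Theta Wr(Kr)^{d-1}$ points of $Z_{v,W}$. Hence $X'_v$ satisfies \eqref{frost} with a constant $\lessapprox\Theta W/(K\delta)$; larger radii follow because $X'_v$ lies in a slab. Applying \eqref{mainest} to these sets, with any $\varepsilon>\varepsilon_*$, we obtain
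\[
N\lambda^p\lessapprox K^{p\epsilon_0}(R/K^2)^{\varepsilon}\,\delta^{\frac{2p}J-2\Lambda-1}\,W^{2\Lambda-(d-1)}\,R^{-1-\Lambda}\,\Theta^{2\Lambda}\,\#X .
\]
The powers of $\delta$ and $W$ are bounded, and $p\epsilon_0\le\varepsilon_*$. For $\varepsilon$ close to $\varepsilon_*$ this gives \eqref{target}.

\subsubsection*{The case $\gamma_1>C_0p^{1/3}$}
Now prune all the levels in $(0,m_*\kappa]$. Let $D_0=1_X$ and $D_{\sigma+\epsilon}=\cA D_\sigma$, except that $D_{\theta_0}$ is set to $0$ on $\mathcal Z$. We claim that, for $\sigma\le m_*\kappa$,
\begin{equation}\label{density}
D_\sigma\lessapprox\delta_\sigma:=\min\{1,R^{c+\theta_0-\sigma}\}.
\end{equation}
This is clear for $\sigma\le\theta_0$. On a descendant of a copy $v$ at level $\theta_0$ we have $D_\sigma\lesssim\cA_\sigma1_{X\setminus X_v}+R^{-1}$. There the preimage of a unit ball contains $\lessapprox R^\sigma\cdot\Theta R^{\theta_0}R^{(d-1)\sigma}$ points of $X\setminus X_v$, so \eqref{density} follows from \eqref{Abound}.

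Write $J(\sigma)=J_j$ for $\sigma\in((j-1)\kappa,j\kappa]$, and let
\[
\mathfrak m_0=\|a_0\|^2,\qquad\mathfrak m_\sigma=\sum(D_\sigma/\delta_\sigma)^{2/J(\sigma)}|a_\sigma|^2 .
\]
By \eqref{density}, and since $J(\sigma)$ is nondecreasing, we may replace $J(\sigma)$ by $J(\sigma+\epsilon)$ in an upper bound for $\mathfrak m_\sigma$. Proposition \ref{p:dec}, with $D=D_\sigma/\delta_\sigma$, then gives
\[
\mathfrak m_\sigma\lessapprox K^{\epsilon_0}(\delta_{\sigma+\epsilon}/\delta_\sigma)^{2/J(\sigma+\epsilon)}\,\mathfrak m_{\sigma+\epsilon}+R^{-l_0}N .
\]
Here we used that $a_{\theta_0}$ vanishes on $\mathcal Z$. We iterate from $\mathfrak m_0\gtrapprox\lambda N$ to $\mathfrak m_{m_*\kappa}\lessapprox N$. The error terms are absorbed, because $l+\epsilon_0<l_0$. With $j_1=\min\{m_*,\,j_0+\lceil cm\rceil\}$ we obtain
\begin{equation}\label{loss}
l\ge\kappa\sum_{j_1<j\le m_*}\frac2{J_j}-\epsilon_0 .
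\end{equation}

On the other hand, up to $o(1)$ we have $\gamma_j\le h_{j+2}$ and $\gamma_j\le h_{m-j}$, and these indices are all distinct. So \eqref{initial} and $2\Lambda\le d-1$ give
\[
h(1)\ge2\Lambda\kappa(j_0-1)+\kappa j_1\gamma_1+2\kappa\sum_{j_1<j\le m_*}\gamma_j-5 .
\]
By \eqref{Jdef} and the inequality between arithmetic and geometric means, there is an absolute constant $C_1$ with
\[
2\gamma_j+\frac{2p}{J_j}\ge4\sqrt p-C_1p^{1/3}\ge2\Lambda+C_0p^{1/3},
\]
provided that $C_0\ge C_1$. We also have $\gamma_1>C_0p^{1/3}$, $\kappa m_*\ge\frac14$, and $\kappa(j_0-1+m_*-j_1)\ge\frac12-c-4\kappa$. Combining these with \eqref{loss},
\[
h(1)+pl\ge\Lambda(1-2c)-8\Lambda\kappa+\tfrac14C_0p^{1/3}-6 .
\]
Since $8\Lambda\kappa\le16p^{1/3}$, the right side is at least $1+\Lambda(1-2c)$ if $C_0\ge100$. By \eqref{count},
\[
N\lambda^p\lesssim R^{-h(1)-pl}\#X\le R^{-1-\Lambda}\,\Theta^{2\Lambda}\,\#X .
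\]
Thus \eqref{target} holds in both cases, and Proposition \ref{p:main} is proved. \qed

\end{document}
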